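\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Non-vanishing and independence of Bloch's elements in $K_2$ of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bloch attached an element of $K_2$ to each torsion point of an elliptic curve. We prove that over any number field, and for any point of order at least $3$, this element has infinite order, with the sole exception of the points with $x=0$ on the curves $y^2+cy=x^3$. We also show that the elements coming from a subgroup of order $N$ generate a group of rank at least $c_0N/\log N-1$, where $c_0>0$ is an absolute constant. The same bound holds for Beilinson's Eisenstein symbols of every weight.
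\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $F$, and let $K_2^T(E)\subset K_2(F(E))$ be the kernel of the tame symbols. Let $H\subset E(F)$ be a subgroup of finite order $N$. For $Q\in H$ choose a function $f_Q$ with divisor $N(Q)-N(O)$. Bloch's construction \cite[Lecture 10]{Bloch}, in the form given in \cite[\S 4.1]{BJLR}, attaches to each $Q\neq O$ the element
\[
S_{H,Q}=\sum_{Q'\in H\setminus\{O,Q\}}\left\{\frac{f_Q}{f_Q(Q')},\frac{f_{Q'}}{f_{Q'}(Q)}\right\}\in K_2^T(E).
\]
We put $S_{H,O}=0$, and $S_P=S_{\langle P\rangle,P}$ for a torsion point $P$. These are the standard elements with which Beilinson's conjecture on $L(E,2)$ is tested. They are the case $k=1$ of Beilinson's Eisenstein symbol \cite{Beilinson,Deninger}
\[
\mathcal{E}^k_H:\Q[H]^0\to H^{k+1}_{\mathcal M}(E^k,\Q(k+1)),
\]
defined on the divisors of degree $0$ supported in $H$. The construction does not tell us whether the elements are non-zero on a given curve, or how many of them are independent.

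For curves with complex multiplication, Bloch and Deninger \cite{Deninger} obtained non-vanishing results by relating regulators to $L$-values. Bloch and Grayson \cite{BG} computed the regulators for many curves over $\Q$, and found unexpected linear relations between them. Ross \cite{Ross} studied the curves over $\Q$ with a rational torsion point of order at least $3$, and produced elements of infinite order outside a finite set of isomorphism classes.

More recently, Liu and de Jeu \cite{LJ} and Brunault, de Jeu, Liu and Rodriguez Villegas \cite{BJLR} proved linear independence in certain families over fields of degree $2$, $3$ and $4$, when the parameter of the family is large. There $H$ is fixed, and the proof rests on the behaviour of the regulator as the curve degenerates. The regulator on the universal curve is an Eichler integral of an Eisenstein series of weight $3$, see \cite{GHLL}. We are not aware of earlier results that apply to all curves, all number fields and all $N$.

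In this article we prove two such results. The first one settles the question of non-vanishing.

\begin{thm}\label{thm:A}
Let $E$ be an elliptic curve over a number field $F$, and let $P\in E(F)$ have finite order $N\geq 3$. Then $S_P$ has infinite order in $K_2^T(E)$, unless $(E,P)$ is isomorphic to
\[
(y^2+cy=x^3,\ (0,0))
\]
for some $c\in F^\times$. In that case $N=3$ and $S_P=0$.
\end{thm}

The second one concerns linear independence. As there are only $N$ elements, the bound is optimal up to a factor $O(\log N)$.

\begin{thm}\label{thm:B}
There is an absolute constant $c_0>0$ with the following property. Let $E$ be an elliptic curve over a number field $F$, and let $H\subset E(F)$ be a subgroup of order $N\geq 2$.
\begin{enumerate}
\item The elements $S_{H,Q}$ with $Q\in H$ generate a subgroup of $K_2^T(E)$ of rank at least $c_0N/\log N-1$.
\item For every $k\geq1$, the image of $\mathcal E_H^k$ has dimension at least $c_0N/\log N-1$.
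\end{enumerate}
\end{thm}

Note that $c_0$ depends neither on the curve, nor on the degree of $F$, nor on $k$.

Both proofs use all places of $F$ at once, through the fact that the local N\'eron heights of a torsion point add up to zero. In \S\ref{sec:neron} and \S\ref{sec:reg} we write the local heights and the local regulators as Fourier series indexed by the same lattices. In \S\ref{sec:dilog} we study the zeros of the complex regulator, and show that a torsion point at which it vanishes has smaller local height than its multiples have on average. In \S\ref{sec:A} we find the opposite inequality at the finite places and deduce Theorem \ref{thm:A}.

Theorem \ref{thm:B} is proved in \S\ref{sec:B}, which does not depend on \S\ref{sec:dilog} and \S\ref{sec:A}. Each local regulator has a leading Fourier mode, which defines a character of $H$, and we show that many different characters must occur. For this we smooth the local heights by a method of Elkies \cite[VI, \S5]{Lang}. Averages of local heights over torsion points were used by Hindry and Silverman \cite{HS} to bound the torsion of curves with integral $j$-invariant.

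\section{N\'eron functions}\label{sec:neron}

The elements above are compatible with base change, and a linear relation over $F$ persists over every extension. Replacing $F$ by a finite extension, we assume from now on that $E$ has good or split multiplicative reduction at every finite place.

The letter $v$ will denote an embedding $F\to\C$ or a finite place of $F$. We put $n_v=1$ in the first case. If $v$ lies above $p$, we put $n_v=[F_v:\Q_p]$ and normalise $|p|_v=1/p$. Let $\Sigma$ be the finite set consisting of the embeddings and the places of multiplicative reduction. We write $e(x)=e^{2\pi ix}$, and $B_k$ for the Bernoulli polynomials.

\subsection{Uniformisation}
To each $v\in\Sigma$ we attach a number $L_v>0$, a discrete subgroup $\Lambda_v\subset\C$, and characters $\chi_\omega$ of the group of points of $E$, indexed by $\omega\in\Lambda_v$.

If $v$ is an embedding, write $E(\C)=\C/\Lambda_v$ with $\Lambda_v=\Z+\tau\Z$ and $\tau$ in the standard fundamental domain. Put $q=e(\tau)$ and
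\[
L_v=-\log|q|\geq \pi\sqrt3,\qquad \chi_{m+n\tau}(x+t\tau)=e(mt-nx)\quad(x,t\in\R).
\]
If $v$ is a place of multiplicative reduction, write $E(\overline{F}_v)=\overline F_v^\times/q^{\Z}$. Each point has a representative $u$ with $|u|_v=|q|_v^t$ and $0\leq t<1$. Put
\[
L_v=-\log|q|_v,\qquad \Lambda_v=\Z,\qquad \chi_m(u)=e(mt).
\]
In both cases $1$ is a shortest non-zero vector of $\Lambda_v$. A sum $\sum'_\omega$ runs over $\Lambda_v\setminus\{0\}$.

\subsection{Local heights}
Let $\lambda_v$ be the N\'eron function at $v$. We need the following formulas from \cite[VI, \S\S2--4]{Silverman}. If $v$ is an embedding, $z=x+t\tau$ and $u=e(z)$, then
\begin{equation}\label{eq:lambda-arch}
\lambda_v(z)=\frac{L_v}{2}B_2(t)-\log|1-u|-\sum_{n\geq1}\log|(1-q^nu)(1-q^n/u)|.
\end{equation}
This formula is valid for any choice of basis of the period lattice. At a place of multiplicative reduction,
\begin{equation}\label{eq:lambda-mult}
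\lambda_v(u)=\frac{L_v}{2}B_2(t)-\log|1-u|_v\geq \frac{L_v}{2}B_2(t).
\end{equation}
At a place of good reduction, $\lambda_v(Q)=\frac12\max(0,\log|x(Q)|_v)\geq0$, where $x$ is the coordinate on a minimal Weierstrass model. Finally, since torsion points have canonical height zero,
\begin{equation}\label{eq:global}
\sum_v n_v\lambda_v(Q)=0\qquad (Q\in E(F)_{\mathrm{tors}},\ Q\neq O).
\end{equation}

The next lemma is Elkies' smoothing inequality.

\begin{lem}\label{lem:elkies}
For $v\in\Sigma$, $\varepsilon>0$ and $Q\in E(F)\setminus\{O\}$ we have
\[
{\sum_\omega}'\frac{e^{-\varepsilon|\omega|^2}}{|\omega|^2}\chi_\omega(Q)\leq\frac{4\pi^2}{L_v}\lambda_v(Q)+\varepsilon .
\]
\end{lem}

\begin{proof}
Let $G$ be the function $4\pi^2\lambda_v/L_v$ on $E(\C)$ if $v$ is an embedding, and the function $2\pi^2B_2(t)$, $0\leq t<1$, on $\R/\Z$ otherwise. Its Fourier series is $\sum'_\omega|\omega|^{-2}\chi_\omega$; in the first case this is Kronecker's second limit formula. The left hand side is therefore the convolution of $G$ with the heat kernel $\theta_\varepsilon=\sum_{\omega\in\Lambda_v}e^{-\varepsilon|\omega|^2}\chi_\omega$, which is positive by Poisson summation. It tends to $G(Q)\leq 4\pi^2\lambda_v(Q)/L_v$ as $\varepsilon\to0$, and its derivative with respect to $\varepsilon$ is $1-\theta_\varepsilon(Q)\leq1$.
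\end{proof}

\section{Regulators}\label{sec:reg}

For $v\in\Sigma$ and $k\geq1$, consider the absolutely convergent series
\[
R^k_v(Q)={\sum_\omega}'\frac{\chi_\omega(Q)}{\omega^k|\omega|^2}.
\]
We abbreviate $R_v=R^1_v$; this is an odd function of $Q$. At a finite place, $R_v^k$ is a non-zero constant multiple of $B_{k+2}(t)$.

The following proposition is well known. We include a short argument at the finite places.

\begin{prop}\label{prop:reg}
For each $v\in\Sigma$ there is a homomorphism $r_v:K_2(F(E))\to\C$ such that $r_v(S_{H,Q})=-N^3R_v(Q)$ for all $Q\in H$.
\end{prop}

\begin{proof}
We first show that there is a homomorphism satisfying
\begin{equation}\label{eq:diamond}
r_v(\{f,g\})=\sum_{i,j}m_in_jR_v(A_i-B_j)
\end{equation}
whenever $\dv f=\sum m_i(A_i)$ and $\dv g=\sum n_j(B_j)$. For an embedding this is due to Bloch \cite{Bloch}, and $r_v(\{f,g\})$ is a constant multiple of
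\[
\int_{E(\C)}(\log|f|\,d\arg g-\log|g|\,d\arg f)\wedge d\bar z.
\]

Let $v$ be finite, and let $\nu_f(t)$ be minus the logarithm of the Gauss norm of $f$ on the circle $|u|_v=|q|_v^t$. This is a continuous piecewise linear function on $\R/\Z$, and $\nu_{fg}=\nu_f+\nu_g$. By the ultrametric inequality, the closed path $(\nu_f,\nu_{1-f})$ lies in a union of three rays issuing from the origin, so it encloses no area. Hence $\{f,g\}\mapsto\int_0^1\nu_f\,d\nu_g$ is well defined on $K_2(F(E))$. By the theory of Newton polygons, $\nu_f''=-L_v\sum m_i\delta_{t(A_i)}$. Parseval's formula now gives
\[
\int_0^1\nu_f\,d\nu_g=2\pi i\Bigl(\frac{L_v}{4\pi^2}\Bigr)^2\sum_{i,j}m_in_jR_v(A_i-B_j),
\]
which proves \eqref{eq:diamond} after rescaling.

By \eqref{eq:diamond}, the term of $S_{H,Q}$ indexed by $Q'$ is sent to $N^2(R_v(Q-Q')-R_v(Q)+R_v(Q'))$. This expression vanishes for $Q'\in\{O,Q\}$, so we may sum it over all of $H$. The sum of the odd function $R_v$ over $H$ is zero, and the result follows.
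\end{proof}

For the second part of Theorem \ref{thm:B} we quote the analogous statement in higher weight.

\begin{prop}\label{prop:regk}
For each $v\in\Sigma$ and $k\geq1$ there is a $\Q$-linear map $H^{k+1}_{\mathcal M}(E^k,\Q(k+1))\to\C$ which sends $\mathcal E^k_H((Q)-(O))$ to $R^k_v(Q)-R^k_v(O)$ for all $Q\in H$.
\end{prop}

For an embedding, the map is a multiple of one Hodge component of the Beilinson regulator, computed in \cite[\S10]{Deninger}. At a finite place it is a multiple of the boundary map, which Schappacher and Scholl \cite{SS} express in terms of $B_{k+2}(t)$.

\section{The elliptic dilogarithm}\label{sec:dilog}

In this section we work with a complex curve $\C/(\Z+\tau\Z)$ and drop the index $v$. We put $L_0=\pi\sqrt3=5.4413\ldots$, so that $L\geq L_0$ and $|q|<0.004334$. Let $z=x+t\tau$ be a non-zero point. Since $\lambda$ is even and $R$ is odd, we may assume that $0\leq t\leq\frac12$. Put
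\[
u=e(z),\qquad w=q/u,\qquad a=-\log|u|=tL,\qquad b=-\log|w|=L-a.
\]
For $\xi\neq1$ with $|\xi|=e^{-c}\leq1$, let
\[
D(\xi)=\sum_{m\geq1}\frac{1+mc}{m^2}\Im \xi^m,\qquad J(\xi)=-c\log|1-\xi|=c\sum_{m\geq1}\frac{\Re\xi^m}{m}.
\]
Thus $D$ is the Bloch--Wigner dilogarithm. Bloch's expansion of the series $R$, see \cite[Theorem 1]{Zagier}, reads $R(z)=-4\pi^3L^{-2}(D_E(z)-iJ_E(z))$, where
\begin{align}
D_E(z)&=\sum_{n\geq0}\bigl(D(q^nu)-D(q^nw)\bigr),\label{eq:D}\\
J_E(z)&=\frac{ab(b-a)}{6L}+\sum_{n\geq0}\bigl(J(q^nu)-J(q^nw)\bigr).\label{eq:J}
\end{align}
So $R(z)=0$ if and only if $D_E(z)=J_E(z)=0$.

\subsection{Two regions with only trivial zeros}

\begin{lem}\label{lem:small}
If $t\leq\frac1{20}$ and $R(z)=0$, then $2z=0$.
\end{lem}

\begin{proof}
Write $u=\pm e^{-a+i\theta}$ with $|\theta|\leq\pi/2$. The partial derivatives of $D(\xi)$ and $J(\xi)$ with respect to $c$ and $\arg\xi$ are bounded in absolute value by $(1+c)/(e^c-1)$. For $n\geq1$ we join $q^{n-1}w$ to $q^nu$ by the path $\pm q^ne^{s(-a+i\theta)}$, $-1\leq s\leq1$, along which $c\geq c_n:=(n-\frac1{20})L$. Then \eqref{eq:D} and \eqref{eq:J} give
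\begin{equation}\label{eq:tails}
|D(u)|\leq\epsilon(a+|\theta|),\qquad \Bigl|\frac{ab(b-a)}{6L}+J(u)\Bigr|\leq\epsilon(a+|\theta|),
\end{equation}
where $\epsilon=2\sum_{n\geq1}(1+c_n)/(e^{c_n}-1)$. The quantity $e^{L/20}\epsilon$ decreases with $L$ and equals $0.093\ldots$ at $L_0$. Hence $\epsilon\leq0.1e^{-a}$.

We now bound the left hand sides from below. The two terms of $D(u)=\Im\mathrm{Li}_2(u)-a\arg(1-u)$ have the same sign, so
\[
|D(u)|\geq|\Im u|\int_0^1\frac{-\log s}{|1-su|^2}\,ds\geq|\Im u|\log2\geq0.44\,e^{-a}|\theta|.
\]
Moreover $b(b-a)/(6L)\geq L/6-a/2$ and $\log|1-u|\leq\log(2\cosh(a/2))-a/2$. Therefore
\[
\frac{ab(b-a)}{6L}+J(u)\geq a\Bigl(\frac L6-\log\bigl(2\cosh\tfrac{L}{40}\bigr)\Bigr)\geq0.2\,a,
\]
because the last bracket increases with $L$ and equals $0.204\ldots$ at $L_0$. Comparing with \eqref{eq:tails}, we get $|\theta|\leq\frac14(a+|\theta|)$ and $a\leq\frac12(a+|\theta|)$. Thus $a=\theta=0$.
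\end{proof}

\begin{lem}\label{lem:half}
If $t=\frac12$ and $R(z)=0$, then $2z=0$.
\end{lem}

\begin{proof}
Here $a=b$ and $r:=|u|=|w|=|q|^{1/2}<0.066$. Put $\delta_{n,m}=q^{nm}(u^m-w^m)$. Then
\[
0=\frac{J_E(z)}{a}+i\frac{D_E(z)}{1+a}=\sum_{n\geq0,\ m\geq1}\Bigl(\frac{2n+1}{m}\Re\delta_{n,m}+i\,\frac{1+(2n+1)ma}{(1+a)m^2}\Im\delta_{n,m}\Bigr).
\]
The term $(n,m)=(0,1)$ is $u-w$. In each term both coefficients are at most $(2n+1)/m$, and $|\delta_{n,m}|\leq mr^{(2n+1)m-1}|u-w|$. Grouping the terms by $l=(2n+1)m$, we obtain
\[
|u-w|\leq|u-w|\sum_{l\geq2}l^2r^{l-1}\leq0.31\,|u-w|.
\]
Hence $u=w$, that is $u^2=q$.
\end{proof}

\subsection{Points of order $3$}

\begin{prop}\label{prop:three}
Up to isomorphism there is exactly one pair consisting of a complex elliptic curve and a point $z$ of order $3$ with $R(z)=0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:small} such a point has $t=\frac13$. Then $q=u^3$ and $w=u^2$, so the pair is determined by $u$. Write $u=-re^{i\phi}$, where $0<r\leq r_0:=e^{-\pi/\sqrt3}<0.164$. Put $\gamma_l=\sum_{n\mid l}\left(\frac n3\right)n^2$. Then \eqref{eq:J} becomes $J_E(z)=a\,\Phi(r,\phi)$ with
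\[
\Phi(r,\phi)=-\frac{\log r}{9}-r\cos\phi-\frac32r^2\cos2\phi-\frac13r^3\cos3\phi+\sum_{l\geq4}\frac{\gamma_l}{l}(-r)^l\cos l\phi .
\]
Since $|\gamma_l|\leq\zeta(2)l^2$, we have $\sum_{l\geq4}l|\gamma_l|r^{l-1}<0.7$. This shows that $\Phi(r,0)$ is strictly decreasing in $r$. Together with $1-\cos l\phi\leq l^2(1-\cos\phi)$, it also gives
\[
\Phi(r,\phi)-\Phi(r,0)\geq0.3\,r(1-\cos\phi).
\]
So $\Phi$ attains its minimum only at $u=-r_0$.

This value of $u$ corresponds to $\tau=(3+\sqrt{-3})/2$ modulo $\Z$, and to the point $z=(3+\sqrt{-3})/6$. The lattice is then stable under $\zeta=e(1/3)$, and $\zeta z-z=-1$. The substitution $\omega\mapsto\zeta\omega$ shows that $R(\zeta z)=\zeta^{-1}R(z)$, so $R(z)=0$. Hence the minimum of $\Phi$ is zero, and $J_E(z)>0$ for every other value of $u$.
\end{proof}

\subsection{Points of higher order}

We compare the local height of a zero of $R$ with that of its multiples.

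\begin{lem}\label{lem:Psi}
If $t>0$ and $J_E(z)=0$, then $-\lambda(z)\geq\Psi(t,L)$, where
\[
\Psi(t,L)=\frac{L(1-2t^2)}{12}-\frac{1.045\,e^{-(1-t)L}+1.009\,e^{-(1+t)L}}{t}.
\]
\end{lem}

\begin{proof}
Combining \eqref{eq:lambda-arch} and \eqref{eq:J} so as to cancel the term $\log|1-u|$, we find
\[
-\lambda(z)+\frac{J_E(z)}{a}=\frac{L(1-2t^2)}{12}+\frac1t\sum_{n\geq1}n\bigl(\log|1-q^n/u|-\log|1-q^nu|\bigr).
\]
All the arguments $\xi=q^nu^{\pm1}$ satisfy $|\xi|<0.066$, so $-1.035|\xi|\leq\log|1-\xi|\leq|\xi|$. It remains to use $\sum_{n\geq1}n|q|^n\leq1.009|q|$.
\end{proof}

\begin{lem}\label{lem:average}
If $z$ has order $N\geq2$, then
\[
-\sum_{j=1}^{N-1}\lambda(jz)\leq\frac12\log N+\delta(L),\qquad\text{where}\quad\delta(L)=\frac L{12}-\frac12\log L+0.414.
\]
\end{lem}

\begin{proof}
The function $\ell(\tau)=\frac12\log(2\pi\Im\tau)+2\log|\eta(\tau)|$ is invariant under $\mathrm{SL}_2(\Z)$. On the fundamental domain, the product expansion of $\eta$ gives
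\[
\Bigl|\ell(\tau)-\frac12\log L+\frac L{12}\Bigr|\leq\frac{2|q|}{(1-|q|)^2}<0.009 .
\]
The maximum of $\frac12\log L-L/12$ is attained at $L=6$ and is less than $0.396$. So $\ell<0.405$ on the whole upper half-plane.

Choose another uniformisation $\C/(\Z+\tau'\Z)$ in which $z=1/N$. Summing \eqref{eq:lambda-arch} over the multiples of $z$ gives
\[
-\sum_{j=1}^{N-1}\lambda(jz)=\log N+2\log\Bigl|\frac{\eta(N\tau')}{\eta(\tau')}\Bigr|=\frac12\log N+\ell(N\tau')-\ell(\tau),
\]
and we conclude with the two estimates above.
\end{proof}

\begin{prop}\label{prop:arch}
If $z$ has order $N\geq4$ and $R(z)=0$, then
\[
\sum_{j=1}^{N-1}\bigl(\lambda(jz)-\lambda(z)\bigr)>0 .
\]
\end{prop}

\begin{proof}
By Lemmas \ref{lem:small} and \ref{lem:half} we have $\frac1{20}<t<\frac12$. Since $Nt\in\Z$, it follows that $t\leq\frac12-\frac1{2N}$. By Lemmas \ref{lem:Psi} and \ref{lem:average}, the sum is at least
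\[
(N-1)\Psi(t,L)-\tfrac12\log N-\delta(L).
\]
This expression increases with $L$, because $\partial\Psi/\partial L\geq\frac1{24}$ and $\delta'<\frac1{12}$. As $\delta(L_0)<0.021$, it is enough to prove that
\begin{equation}\label{eq:goal}
(N-1)\Psi(t,L_0)-\tfrac12\log N>0.021 .
\end{equation}
Direct evaluation gives
\[
\Psi(\tfrac1{20},L_0)>0.265,\qquad\Psi(\tfrac14,L_0)>0.321,\qquad\Psi(\tfrac25,L_0)>0.207,\qquad\Psi(\tfrac12,L_0)>0.088 .
\]
If $N=4$, then $t=\frac14$ and \eqref{eq:goal} holds.

Let $N\geq5$. The function $t\mapsto\Psi(t,L_0)$ is concave, since $e^{ct}/t$ is convex on $t>0$ for every real $c$. It therefore exceeds $0.207$ on $[\frac1{20},\frac25]$, and exceeds $0.088+1.19(\frac12-t)$ on $[\frac25,\frac12]$. In both cases $\Psi(t,L_0)>0.088+0.595/N$. Finally, the function
\[
(N-1)\Bigl(0.088+\frac{0.595}N\Bigr)-\frac12\log N
\]
equals $0.023\ldots$ at $N=5$, and its derivative $0.088-0.5/N+0.595/N^2$ is positive for $N\geq5$. This proves \eqref{eq:goal}.
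\end{proof}

\section{Non-vanishing}\label{sec:A}

At the finite places, the local height of $P$ is again at most that of its multiples. Through \eqref{eq:global}, this will impose on the embeddings an inequality opposite to that of Proposition \ref{prop:arch}.

\begin{lem}\label{lem:finite}
Let $v$ be a finite place and let $P\in E(F)$. If $v\in\Sigma$, assume that $R_v(P)=0$. Then $\lambda_v(jP)\geq\lambda_v(P)$ for every integer $j$ with $jP\neq O$.
\end{lem}

\begin{proof}
At a place of good reduction $\lambda_v\geq0$, and for $c>0$ the points with $\lambda_v\geq c$ form, together with $O$, a subgroup of the formal group. This gives the claim.

If $v\in\Sigma$, the hypothesis says that $B_3(t)=0$, so $t\in\{0,\frac12\}$. If $t=0$, then $|u|_v=1$ and $|1-u^j|_v\leq|1-u|_v$, and we apply \eqref{eq:lambda-mult}. If $t=\frac12$, then $\lambda_v(P)=\frac12L_vB_2(\frac12)$, which by \eqref{eq:lambda-mult} is the minimum of $\lambda_v$.
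\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $P=(0,0)$ on $y^2+cy=x^3$ we have $-P=(0,-c)$, and we may take $f_P=y$ and $f_{-P}=y+c$. Thus $S_P=\{-y/c,1+y/c\}=0$.

Conversely, suppose that $S_P$ has finite order. By Proposition \ref{prop:reg}, $R_v(P)=0$ for all $v\in\Sigma$. If $N\geq4$, consider the identity
\[
\sum_vn_v\sum_{j=1}^{N-1}\bigl(\lambda_v(jP)-\lambda_v(P)\bigr)=0,
\]
which follows from \eqref{eq:global}. The inner sum is non-negative at every finite place by Lemma \ref{lem:finite}, and positive at every embedding by Proposition \ref{prop:arch}. This is a contradiction.

So $N=3$. Over the original field of definition we can write $E$ as $y^2+a_1xy+a_3y=x^3$ with $P=(0,0)$, and $a_1^3/a_3$ depends only on the isomorphism class of the pair. Fix an embedding into $\C$. The function $R$ vanishes at $P$, and also at the point $(0,0)$ of $y^2+y=x^3$ by the first paragraph. By Proposition \ref{prop:three} the two pairs are isomorphic over $\C$. Hence $a_1=0$.
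\end{proof}

\begin{rem}
We have shown that $R_v(P)\neq0$ for some $v\in\Sigma$, outside the exceptional case. So $S_{H,P}$ has infinite order for every finite subgroup $H$ containing $P$. Moreover, if $S_P$ has trivial boundary at the places of multiplicative reduction, then its Beilinson regulator is non-zero.
\end{rem}

\section{Linear independence}\label{sec:B}

Let $H\subset E(F)$ have order $N\geq2$, and let $\widehat H$ be its character group. For $v\in\Sigma$, restriction defines a homomorphism
\[
\rho_v:\Lambda_v\to\widehat H,\qquad\omega\mapsto\chi_\omega|_H .
\]
We give $v$ the weight $\mu_v=n_vL_v/\sum_{v'\in\Sigma}n_{v'}L_{v'}$, so that the weights add up to $1$.

All implied constants in this section are absolute. Distinct points of $\Lambda_v$ are at distance at least $1$, so at most $(2X+1)^2$ of them satisfy $|\omega|\leq X$. Consequently
\begin{equation}\label{eq:lattice}
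{\sum_\omega}'\frac{e^{-|\omega|^2/N}}{|\omega|^2}\ll\log N,\qquad\sum_{|\omega|\geq X}\frac1{|\omega|^3}\ll\frac1X\quad(X\geq1).
\end{equation}

The next proposition says that the short vectors of the groups $\Lambda_v$ cannot be concentrated on few characters of $H$.

\begin{prop}\label{prop:spread}
For every $\psi\in\widehat H$ we have
\[
M(\psi):=\sum_{v\in\Sigma}\mu_v\sum_{\substack{\omega\in\Lambda_v\setminus\{0\}\\ \rho_v(\omega)=\psi}}\frac{e^{-|\omega|^2/N}}{|\omega|^2}\ll\frac{\log N}{N}.
\]
\end{prop}

\begin{proof}
The function $h(Q)=\sum_\psi M(\psi)\psi(Q)$ on $H$ is real, and $h(O)\ll\log N$ by \eqref{eq:lattice}. Let $Q\neq O$. Since $\lambda_v\geq0$ outside $\Sigma$, equation \eqref{eq:global} gives $\sum_{v\in\Sigma}n_v\lambda_v(Q)\leq0$. Lemma \ref{lem:elkies} with $\varepsilon=1/N$ then shows that $h(Q)\leq1/N$, and so $|h(Q)|\leq2/N-h(Q)$. On the other hand $\sum_{Q\in H}h(Q)=NM(1)\geq0$. By Fourier inversion,
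\[
NM(\psi)\leq\sum_{Q\in H}|h(Q)|\leq h(O)+2-\sum_{Q\neq O}h(Q)\leq2h(O)+2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:rank}
There is an absolute constant $c_0>0$ such that, for every $k\geq1$, the functions $R^k_v|_H$ with $v\in\Sigma$, together with the constant function $1$, span a complex vector space of dimension at least $c_0N/\log N$.
\end{prop}

\begin{proof}
By decreasing $c_0$ we may assume that $N$ exceeds any given absolute constant. Using \eqref{eq:lattice}, fix an absolute constant $X$ such that $\sum_{|\omega|\geq X}|\omega|^{-3}\leq\frac12$ for every $\Lambda_v$. Call $v$ \emph{regular} if the kernel of $\rho_v$ contains no non-zero vector of length at most $X+1$.

Each $v$ which is not regular contributes $\gg\mu_v$ to $M(1)$. By Proposition \ref{prop:spread} these places have total weight $O(\log N/N)$, so the regular places have total weight at least $\frac12$. Similarly, for a given $\psi$, the places with $\rho_v(1)=\psi$ have total weight $\ll M(\psi)\ll\log N/N$. We can therefore choose regular places $v_1,\ldots,v_s$, with $s\gg N/\log N$, such that the characters $\psi_i=\rho_{v_i}(1)$ are distinct.

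Let $A$ be the $s\times s$ matrix of Fourier coefficients
\[
A_{ij}=\frac1N\sum_{Q\in H}R^k_{v_i}(Q)\overline{\psi_j(Q)}=\sum_{\substack{\omega\in\Lambda_{v_i}\setminus\{0\}\\ \rho_{v_i}(\omega)=\psi_j}}\frac1{\omega^k|\omega|^2}.
\]
Its rank is at most the dimension in the statement. Since $|\omega|\geq1$, every term is bounded by $|\omega|^{-3}$. Thus $\sum_j|A_{ij}|\ll1$ for each $i$, and $\sum_{i,j}|A_{ij}|^2\ll s$.

In the diagonal entry $A_{ii}$, the vector $\omega=1$ contributes $1$. Any other $\omega$ which occurs satisfies $|\omega-1|>X+1$, because $v_i$ is regular. Hence $|A_{ii}-1|\leq\frac12$, and $|\operatorname{tr}A|\geq s/2$. Now $|\operatorname{tr}A|$ is at most the sum of the singular values of $A$, so the Cauchy--Schwarz inequality gives
\[
\operatorname{rank}A\geq\frac{|\operatorname{tr}A|^2}{\sum_{i,j}|A_{ij}|^2}\gg s\gg\frac N{\log N}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
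By Proposition \ref{prop:rank}, the matrix $(R^k_v(Q)-R^k_v(O))_{v\in\Sigma,\,Q\in H}$ has rank at least $c_0N/\log N-1$. By Proposition \ref{prop:regk}, each linear relation between the classes $\mathcal E^k_H((Q)-(O))$ is also a relation between the columns of this matrix. This proves (2). For $k=1$ we have $R_v(O)=0$, and (1) follows in the same way from Proposition \ref{prop:reg}.
\end{proof}

\begin{rem}
Suppose that $j(E)$ is an algebraic integer. Then $\Sigma$ consists of embeddings only, and the lower bound of Theorem \ref{thm:B} holds for the Beilinson regulators of our elements. If $E$ and the points of $H$ are defined over a field of degree $d$, the rows of the last matrix depend, up to scaling, only on the $d$ embeddings of that field. We recover the bound $N\ll d\log 2d$ of Hindry and Silverman \cite{HS}. A better order of magnitude in Proposition \ref{prop:rank} would thus improve their theorem.
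\end{rem}

\begin{thebibliography}{99}

\bibitem{Beilinson} A.~A.~Beilinson, \emph{Higher regulators of modular curves}, Contemp. Math. \textbf{55}, Part I (1986), 1--34.

\bibitem{Bloch} S.~Bloch, \emph{Higher regulators, algebraic $K$-theory, and zeta functions of elliptic curves}, CRM Monograph Series 11, Amer. Math. Soc., 2000.

\bibitem{BG} S.~Bloch and D.~Grayson, \emph{$K_2$ and $L$-functions of elliptic curves: computer calculations}, Contemp. Math. \textbf{55}, Part I (1986), 79--88.

\bibitem{BJLR} F.~Brunault, R.~de Jeu, H.~Liu and F.~Rodriguez Villegas, \emph{$K_2$ of families of elliptic curves over non-Abelian cubic and quartic fields}, arXiv:2401.04510.

\bibitem{Deninger} C.~Deninger, \emph{Higher regulators and Hecke $L$-series of imaginary quadratic fields I}, Invent. Math. \textbf{96} (1989), 1--69.

\bibitem{GHLL} A.~Graham, A.~Horawa, P.~Lack and Z.~Luo, \emph{Classes in $K_2$ of universal elliptic curves}, arXiv:2612.27556.

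\bibitem{HS} M.~Hindry and J.~H.~Silverman, \emph{Sur le nombre de points de torsion rationnels sur une courbe elliptique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999), 97--100.

\bibitem{Lang} S.~Lang, \emph{Introduction to Arakelov theory}, Springer, 1988.

\bibitem{LJ} H.~Liu and R.~de Jeu, \emph{On $K_2$ of certain families of curves}, Int. Math. Res. Not. (2015), arXiv:1402.4822.

\bibitem{Ross} R.~Ross, \emph{$K_2$ of elliptic curves with sufficient torsion over $\Q$}, Compositio Math. \textbf{81} (1992), 211--221.

\bibitem{SS} N.~Schappacher and A.~J.~Scholl, \emph{The boundary of the Eisenstein symbol}, Math. Ann. \textbf{290} (1991), 303--321.

\bibitem{Silverman} J.~H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Graduate Texts in Mathematics 151, Springer, 1994.

\bibitem{Zagier} D.~Zagier, \emph{The Bloch--Wigner--Ramakrishnan polylogarithm function}, Math. Ann. \textbf{286} (1990), 613--624.

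\end{thebibliography}

\end{document}
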